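\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\title[Fluctuations on the Sierpi\'nski carpet]{Gaussian fluctuations in stochastic homogenization on the Sierpi\'nski carpet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the effective conductance of the level-$n$ Sierpi\'nski carpet graph with i.i.d.\ conductances bounded above and below. For every non-degenerate law, we prove a central limit theorem and show that the relative variance is $\lambda^{n+o(n)}$. The constant $\lambda$ does not depend on the law: it is the decay rate of the sum of the squared cell masses of an energy measure of Brownian motion on the carpet. It satisfies $1/8<\lambda<1$, so the fluctuations are polynomially larger than the inverse square root of the volume. The main step is a gradient estimate in harmonic coordinates, which shows that no bounded set of edges carries the fluctuations.
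\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Stochastic homogenization is a law of large numbers for random media. The next two questions are how large the random error is, and what its distribution is. In this paper, we answer both for the effective conductance of the Sierpi\'nski carpet.

On $\mathbb Z^d$ the answers are known. Gloria and Otto \cite{GO} showed that averaged energies fluctuate like the inverse square root of the volume. Central limit theorems were proved by Nolen \cite{Nolen}, by Biskup, Salvi and Wolff \cite{BSW} and by Rossignol \cite{Rossignol}; see \cite{AKM} for the general theory. These results rest on translation invariance, or on the regularity of the gradients of harmonic functions.

Fractals have neither. Homogenization on finitely ramified fractals goes back to Kozlov \cite{Kozlov} and to Kumagai and Kusuoka \cite{KK}, and was developed in \cite{CHK}. Recently, Cao, Jiao and Qiu \cite{CJQ} proved it for $p$-resistance forms on nested fractals under a weak moment condition. For conductances with a lower bound and a second moment, they bound the random error at level $n$ by $C\gamma^n$, with an unspecified $\gamma<1$ and no limit law. Rammal, Tannous and Tremblay \cite{RTT} had predicted that resistance noise on a fractal is governed by a separate exponent, coming from the fourth moment of the currents. Gaussian limits have been proved for hierarchical lattices \cite{WW}, where the conductance satisfies a finite-dimensional recursion.

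The carpet is infinitely ramified and has no such recursion. Its Brownian motion was constructed in \cite{BB89,KZ} and shown to be unique in \cite{BBKT}. The convergence of deterministic resistances \cite{CC} and the homogenization of a constant anisotropic diffusion \cite{CCQ} are recent. We know of no fluctuation theorem for random conductances on an infinitely ramified fractal.\medskip

Let $\cC_n$ be the normalized conductance between two opposite sides of the level-$n$ carpet graph. Let $\nu$ be the energy measure of the corresponding potential on the carpet itself. We show that there is $\lambda\in(1/8,1)$ such that
\[
\sum_{K_w\text{ an }n\text{-cell}}\nu(K_w)^2\asymp\lambda^n ,
\]
and that for every non-degenerate, uniformly elliptic law of the conductances,
\[
\Var(\cC_n)=\lambda^{n+o(n)},\qquad
\frac{\cC_n-\E\cC_n}{\sqrt{\Var(\cC_n)}}\Longrightarrow\mathcal N(0,1).
\]
See Theorems \ref{thm:energy} and \ref{thm:main}. Thus $\lambda^{n/2}$ is the optimal rate of concentration, up to a subexponential factor. The graph has $8^n$ vertices, so the Euclidean volume law fails.

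The influence of an edge on $\cC_n$ is the energy it dissipates. Rossignol \cite{Rossignol} showed, for a large class of networks, that a Gaussian limit follows if no edge has an influence comparable to the standard deviation. The difficulty is to verify this. Energy concentrates at the corners of the holes, and the strength of that singularity is unknown. We show that whatever the worst singularity is, \emph{every} nonconstant harmonic function reproduces it in many cells. This follows from Theorem \ref{thm:gradient}: the increments of all harmonic functions are dominated by those of two particular ones.

Several ideas are borrowed. Sign alternation on the boundary of a planar network is classical \cite{CIM}, and underlies the Rad\'o--Kneser--Choquet theorem and its extension \cite{AN}. A topological approach to planar unique continuation appears in \cite{BCG}. Quasi-multiplicativity is used as for matrix products \cite{FL}, and the passage to random media follows the compactness method of \cite{AL}. Section \ref{sec:clt} adapts \cite{Rossignol}. Qualitative stochastic homogenization on carpets is announced in the bibliography of \cite{CC}; the version needed here is proved as a tool, and no priority is claimed for it. We treat only the standard planar carpet and quadratic energies, and we do not determine the subexponential factor.\medskip

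The sections are arranged as follows. Section \ref{sec:setting} fixes the setting and states the main theorems. Sections \ref{sec:coord} and \ref{sec:energy} are deterministic: they contain the gradient estimate and the proof of Theorem \ref{thm:energy}. Section \ref{sec:homog} transfers the energy estimates to the random graph, and Section \ref{sec:clt} proves Theorem \ref{thm:main}. Appendix \ref{app} proves a Harnack inequality for functions with two nodal domains.

The letters $c,C$ denote positive constants that may change from line to line, and $a\asymp b$ means $cb\le a\le Cb$.

\section{Geometric setting and random environments}\label{sec:setting}
\subsection{The carpet}
Let $I=\{0,1,2\}^2\setminus\{(1,1)\}$ and $\psi_i(x)=(x+i)/3$. The Sierpi\'nski carpet is the nonempty compact set $K=\bigcup_{i\in I}\psi_i(K)$. For $w\in I^k$, put $\psi_w=\psi_{w_1}\circ\dots\circ\psi_{w_k}$ and call $K_w=\psi_w(K)$ a \emph{$k$-cell}. Put $K^\circ=K\cap(0,1)^2$.

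Let $O_w$ be the intersection of $K$ with the open square of side $3^{1-|w|}$ concentric with $K_w$. Its closure $K_w^*$ is the union of the at most nine $|w|$-cells that meet $K_w$. We write
\[
o_w(f):=\osc_{O_w}f=\sup\nolimits_{O_w}f-\inf\nolimits_{O_w}f .
\]

Let $G$ be the group of the eight isometries of $[-1,1]^2$, and set
\[
X:=\bigcup_{k\ge0}\bigcup_{g\in G}3^kg(K),\qquad W:=X\cap[-1,1]^2,\qquad Q:=X\cap(0,\infty)^2 .
\]
The boundary $\partial Q$ consists of two rays. The sets $X,Q,K^\circ$ are connected and locally path connected, and have no local cut points. A \emph{junction} is a common corner $z$ of four cells of the same level in $K$, such as $(1/3,1/9)$. For large $k$, the set $z+3^{-k}W$ is then a union of four $k$-cells inside $K^\circ$.

\subsection{The Dirichlet form}
Let $(\cE,\cF)$ be the Dirichlet form of Brownian motion on $K$. It is strongly local and invariant under the symmetries of the square, and for some $\rho>1$,
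\[
\cF=\{f\in C(K):f\circ\psi_i\in\cF\text{ for all }i\},\qquad \cE(f)=\rho\sum_{i\in I}\cE(f\circ\psi_i).
\]
Summing over unit cells defines a form on $X$, which we denote in the same way. We write $\Gamma(f,g)$ and $\Gamma(f)$ for the energy measures, and $\cE_P$ for the energy on a union $P$ of cells. A function $f$ is \emph{harmonic} on a relatively open set $O$ if it is locally in $\cF$ and $\cE(f,\psi)=0$ for all $\psi\in\cF$ with compact support in $O$. We use the following published facts.

\begin{enumerate}[label=(F\arabic*),leftmargin=2.8em]
\item $\cE$ is a resistance form, and $|f(x)-f(y)|^2\le C|x-y|^\beta\cE(f)$ on $K$ and on $X$, where $3^\beta=\rho$ \cite{BB99,KZ}.
\item $\Gamma(f)$ does not charge the sides of cells \cite{Hino13}, and is singular with respect to the Hausdorff measure on $K$ \cite{Hino05}.
\item The scale-invariant elliptic Harnack inequality holds \cite{BB89,BB99}.
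\item Let $\cE'\asymp\cE$ be a Dirichlet form with domain $\cF$. Suppose that for each $\ell$ there is a form $\cE'_\ell$ on $\cF$, invariant under the symmetries of the square, with $\cE'(f)=\sum_{|w|=\ell}\cE'_\ell(f\circ\psi_w)$. Then $\cE'$ is a multiple of $\cE$. Indeed, $\cE'$ is local, regular, conservative and invariant under the local symmetries, so \cite[Theorem 1.2]{BBKT} applies.
\item Let $z$ lie on the axis $\{x_1=0\}$. Let $u,v$ be harmonic on a ball $B(z,r)$ of $X$ and odd in $x_1$, with $v>0$ where $x_1>0$. Then $u/v$ extends continuously to the axis. If also $u>0$ where $x_1>0$, then for some $\gamma>0$,
\[
\osc_{B(z,s)}(u/v)\le C(s/r)^\gamma\inf_{B(z,r/C)}(u/v)\quad\text{for }s\le r/C .
\]
This is the boundary Harnack principle \cite{BM,Lierl15} in the inner uniform domain $X\cap\{x_1>0\}$ (see \cite{Lierl22}), after the usual iteration.
\end{enumerate}

We use the maximum principle and the reflection principle without comment. If $f$ is harmonic, or nonnegative and subharmonic, near the support of a cutoff $\chi\in\cF$, then Caccioppoli's inequality gives
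\begin{equation}\label{cacc}
\int\chi^2\,d\Gamma(f)+\cE(\chi f)\le C\int f^2\,d\Gamma(\chi).
\end{equation}
It also holds if $f$ is harmonic only off a closed set on which it vanishes. By (F1), bounded families of such functions are locally equicontinuous. Cutoffs at scale $3^{-k}$ have energy $O(\rho^k)$ for all $k\in\mathbb Z$. Letting $k\to-\infty$ in \eqref{cacc} shows that bounded subharmonic functions on $X$ are constant.

Let $U\in\cF$ minimize $\cE$ among the functions equal to $0$ on the left side of $K$ and to $1$ on the right side.

\subsection{Random environment}
Let $G_n$ be the graph on $I^n$ in which two words are adjacent if their cells share a side. It is a subgraph of $\mathbb Z^2$, and we orient its edges arbitrarily. Let $\omega_e$ be i.i.d.\ with values in $[1,\Lambda]$, for some $\Lambda<\infty$, and with $\Var(\omega_e)>0$. Set
\[
\cD_n^\omega(f):=\rho^n\sum_e\omega_e(\nabla_ef)^2 .
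\]
Let $U_n$ minimize $\cD_n^\omega$ among the functions equal to $0$ on the cells meeting the left side and to $1$ on those meeting the right side. The \emph{effective conductance} is $\cC_n:=\cD_n^\omega(U_n)$.

We view functions on $I^n$ as piecewise constant functions on $K$. The following estimates are known for $\omega\equiv1$ \cite{KZ,GY,MS}, and hence hold uniformly in $\omega$.
\begin{enumerate}[label=(F\arabic*),leftmargin=2.8em,start=6]
\item $|f(v)-f(w)|^2\le C(\dist(K_v,K_w)+3^{-n})^\beta\cD^\omega_n(f)$. If $f_n\to f$ in $L^2(K)$ and $\liminf\cD_n^\omega(f_n)<\infty$, then $f\in\cF$ and $\cE(f)\le C\liminf\cD^\omega_n(f_n)$.
\end{enumerate}
Conversely, let $f_n$ be the cell averages of $f\in\cF$. By (F1), for adjacent $v,w\in I^n$,
\begin{equation}\label{avg}
\rho^n|f_n(v)-f_n(w)|^2\le C\,\Gamma(f)(K_v\cup K_w).
\end{equation}
In particular $\cC_n\asymp1$.

\subsection{Fluctuation theorem}
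The first theorem defines the exponent.

\begin{theorem}\label{thm:energy}
There are $\lambda\in(1/8,1)$ and $\mu>0$ with $\mu^2<\lambda$ such that
\[
\sum_{|w|=k}\Gamma(U)(K_w)^2\asymp\lambda^k,\qquad \max_{|w|=k}\Gamma(U)(K_w)\le\mu^{k+o(k)} .
\]
\end{theorem}

\begin{theorem}\label{thm:main}
For every law of $\omega_e$ as above,
\[
\lim_{n\to\infty}\Var(\cC_n)^{1/n}=\lambda ,
\]
and $(\cC_n-\E\cC_n)/\sqrt{\Var(\cC_n)}$ converges in distribution to a standard Gaussian.
\end{theorem}

\section{Harmonic coordinates}\label{sec:coord}
In this section, we construct a pair $\Phi$ of harmonic functions whose increments dominate those of every harmonic function. We then find a copy of $\Phi$ inside every nonconstant harmonic function.

\subsection{Axes and corners}
\begin{lemma}\label{lem:h}
There are $\theta\in(0,1)$ and a harmonic function $h$ on $X$ with the following properties. It is odd in $x_1$, even in $x_2$, and positive where $x_1>0$. Moreover $h(1,0)=1$, $h(x/3)=\theta h(x)$, and $s\mapsto h(s,0)$ is nondecreasing.
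\end{lemma}
\begin{proof}
Extend $U$ to $W$, oddly in $x_1$ and evenly in $x_2$, and put $h_k(x)=U(3^{-k}x)/U(3^{-k},0)$. For $j\le k$, the quotient $h_k/h_j$ equals $1$ at $(1,0)$. By (F5), it tends to $1$ locally uniformly as $j\to\infty$. So $h_k$ converges to a harmonic function $h$ with the stated symmetries and sign, and $h(x/3)=\theta h(x)$ with $\theta=h(1/3,0)$. Since $h(0)=0$, we have $\theta<1$.

It remains to show that $U(s,0)$ is nondecreasing. Suppose $s<s'$ and $U(s,0)>t>U(s',0)$. By the maximum principle, $(s,0)$ is joined to the right side within $\{U>t\}$, and $(s',0)$ to the left side within $\{U<t\}$. These two paths would have to cross.
\end{proof}

Define $\Phi(x_1,x_2):=(h(x_1,x_2),h(x_2,x_1))$.

\begin{lemma}\label{lem:flux}
Let $u$ be odd in $x_1$ and harmonic near an open interval $J$ of the axis. If $u/h\ge0$ on $J$, then $u\mathbf 1_{\{x_1>0\}}$ is subharmonic near $J$. If $u/h=0$ on $J$, it is harmonic near $J$.
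\end{lemma}
\begin{proof}
Near $J$, the function $(u+\varepsilon h)\mathbf 1_{\{x_1>0\}}$ is nonnegative, and it is harmonic off the axis. So it is subharmonic. Let $\varepsilon\to0$. For the second claim, apply the first to $\pm u$.
\end{proof}

Points have positive capacity, so current could pass through a single corner. The next lemma excludes this.

\begin{lemma}\label{lem:corner}
Let $z$ be a corner of a cell of $X$, and let $N_k$ be the union of the $k$-cells containing $z$. If $f$ is harmonic near $z$, then $\Gamma(f)(N_k)=o(\rho^{-k})$.
\end{lemma}
\begin{proof}
Assume $f(z)=0$. Let $T_k$ be the union of those sides of the cells of $N_k$ that do not contain $z$. It is connected, and it contains the boundary of $N_k$ in $X$. For large $k$, the sets $N_k$ are rescaled copies of each other.

Fix a large $k_0$. Let $g$ equal $0$ at $z$ and $1$ on $T_{k_0}$, and be harmonic elsewhere in $N_{k_0}$. Then $|f|\le Cg$ on $N_{k_0}$. Let $m_k\le m_k'$ be the infimum and supremum of $f/g$ on $N_k\setminus\{z\}$. Apply Harnack's inequality on $T_{k+1}$ to $f-m_kg$ and $m_k'g-f$, and then the maximum principle. This gives $m'_{k+1}-m_{k+1}\le(1-c)(m'_k-m_k)$. So $f/g$ has a limit $b$ at $z$.

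There is $a>0$ with $\cE(g,\psi)=-a\psi(z)$ for all $\psi$ supported near $z$. Hence $g\wedge t$ has energy $at$ for $0<t<1$. With $t=\min_{T_k}g$, (F1) gives $t^2\le C\rho^{-k}at$. By Harnack's inequality, $g\le C\rho^{-k}$ on $N_k$. Thus $f-bg=o(\rho^{-k})$ on $N_k$, and \eqref{cacc} yields $\Gamma(f-bg)(N_k)=o(\rho^{-k})$.

Finally, let $\chi_k$ be a cutoff supported in $N_k$, equal to $1$ near $z$, with energy $O(\rho^k)$. Then $ab=\cE(f-bg,\chi_k)\to0$, so $b=0$.
\end{proof}

\subsection{A gradient estimate}
\begin{theorem}\label{thm:gradient}
Let $O\subset Q$ be open and $A\subset O$ compact. There is $C$ such that every bounded harmonic function $f$ on $O$ satisfies
\[
|f(x)-f(y)|\le C\,(\osc_Of)\,|\Phi(x)-\Phi(y)|\quad\text{for }x,y\in A .
\]
\end{theorem}

The proof uses the following lemma, which is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:nodal}
Let $V\subset X$ be open and connected. Let $A_1,A_2\subset V$ be compact, and assume that $A_1$ has nonempty interior. There is $C$ such that
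\[
\sup\nolimits_{A_2}|\varphi|\le C\sup\nolimits_{A_1}|\varphi|
\]
for every $\varphi\in C(X)$ that is harmonic on $V$ and for which $\{\varphi>t\}$ and $\{\varphi<-t\}$ are connected or empty for all $t>0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:gradient}]
\emph{Step 1. Dipoles.} For a nonempty closed set $Z\subset X$ and $x\notin Z$, let $g_x^Z$ be the Green function and $\nu^Z_x$ the harmonic measure; see \cite{Kigami12}. Thus $\nu_x^Z$ is a probability measure on $Z$, the function $g_x^Z$ is continuous and vanishes on $Z$, $0\le g_x^Z\le C\dist(x,Z)^\beta$, and
\begin{equation}\label{green}
\cE(g^Z_x,\psi)=\psi(x)-\int\psi\,d\nu^Z_x\quad\text{for compactly supported }\psi\in\cF .
\end{equation}
Let $\varphi=g^Z_x-g^Z_y$ and $t\ge0$. Suppose that a component $V$ of $\{\varphi>t\}$ does not contain $x$. Then $(\varphi-t)\mathbf 1_V$ is bounded, subharmonic on $X$ and nonconstant, which is impossible. So $\{\varphi>t\}$ is connected or empty, and likewise $\{\varphi<-t\}$.

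Now take $Z=\partial Q$ and drop it from the notation. For $x\in Q$, we claim that
\begin{equation}\label{poisson}
\Phi(x)=\int\Phi\,d\nu_x .
\end{equation}
The function $u(x)=h(x)-\int h\,d\nu_x$ is harmonic on $Q$, satisfies $0\le u\le h$, and vanishes on $\partial Q$. Extend it oddly in both variables. By (F5), applied to $u+2h$ and $h$ with $r\to\infty$, the ratio $u/h$ is constant. It vanishes at $(1,0)$, so $u=0$. The second coordinate follows by symmetry.\smallskip

\emph{Step 2. The flux changes sign at most twice.} Let $x,y\in Q$, $\varphi=g_x-g_y$ and $\sigma=\nu_x-\nu_y$. We show that there is a nonzero affine function $L$ on $\R^2$ such that
\begin{equation}\label{sign}
(L\circ\Phi)\,\sigma\ \text{ is a nonnegative measure.}
\end{equation}
On the vertical ray let $\kappa$ be the boundary value of $\varphi/\Phi_1$, and on the horizontal ray that of $\varphi/\Phi_2$. By (F5), $\kappa$ is continuous on $\partial Q\setminus\{0\}$. By Lemma \ref{lem:flux} and \eqref{green}, $\sigma\ge0$ on every open interval where $\kappa\ge0$, and $\sigma\le0$ on every open interval where $\kappa\le0$. Lemma \ref{lem:corner}, applied to the extension of $\varphi$ that is odd in both variables, gives $\sigma(\{0\})=0$.

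Order $\partial Q$ as a line. Near a point where $\kappa\ne0$, the function $\varphi$ has the sign of $\kappa$ in $Q$. If $\kappa$ had alternating strict signs at four points, the connected sets $\{\varphi>0\}$ and $\{\varphi<0\}$ would cross. So, after exchanging $x$ and $y$ if necessary, there is a closed interval of $\partial Q$, possibly empty or unbounded, on which $\kappa\ge0$ and off which $\kappa\le0$.

By Lemma \ref{lem:h}, $\Phi$ maps $\partial Q$ monotonically into the boundary of $[0,\infty)^2$, which is a convex curve. So there is a nonzero affine $L$ such that $L\circ\Phi\ge0$ on this interval and $L\circ\Phi\le0$ off it. By continuity, $L\circ\Phi$ vanishes at the endpoints. This proves \eqref{sign}.\smallskip

\emph{Step 3. Compactness.} Suppose the theorem fails. Then there are harmonic functions $f_n$ on $O$ with $|f_n|\le1$, and points $x_n\to x$, $y_n\to y$ in $A$, such that
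\[
|f_n(x_n)-f_n(y_n)|>n|\Phi(x_n)-\Phi(y_n)| .
\]
Define $\varphi_n,\sigma_n,L_n$ for the pair $x_n,y_n$ as in Step 2. Fix a cutoff $\chi$ with compact support in $O$, equal to $1$ near $x$ and $y$. Let $A_2\subset O\setminus\{x,y\}$ be a compact neighborhood of the support of $\Gamma(\chi)$, and put $s_n=\sup_{A_2}|\varphi_n|$. Since $\cE(f_n,\chi\varphi_n)=0$, for large $n$,
\[
f_n(x_n)-f_n(y_n)=\cE(\varphi_n,\chi f_n)=\int f_n\,d\Gamma(\varphi_n,\chi)-\int\varphi_n\,d\Gamma(f_n,\chi).
\]
By \eqref{cacc}, this is $O(s_n)$. Hence $s_n>0$ and $|\Phi(x_n)-\Phi(y_n)|=o(s_n)$.

Normalize the coefficients of $L_n$, and pass to a subsequence with $L_n\to L\ne0$. The set $\Phi(\partial Q)$ contains three non-collinear points. So $|L_n\circ\Phi|\ge c$ on some fixed bounded open interval $J\subset\partial Q$, for large $n$. Since $\sigma_n$ has total mass zero, \eqref{sign} and \eqref{poisson} give
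\[
c\,|\sigma_n|(J)\le\int L_n\circ\Phi\,d\sigma_n\le C|\Phi(x_n)-\Phi(y_n)|=o(s_n).
\]

Now open the window $J$: let $Z=\partial Q\setminus J$ and $\widetilde\varphi_n=g^Z_{x_n}-g^Z_{y_n}$. By \eqref{green},
\[
\widetilde\varphi_n-\varphi_n=\int_Jg^Z_z\,d\sigma_n(z)=o(s_n)\quad\text{uniformly on }X .
\]
Let $A_1$ be a closed ball disjoint from $\overline Q$, so that $\varphi_n=0$ on $A_1$. Then
\[
\sup\nolimits_{A_1}|\widetilde\varphi_n|=o(s_n),\qquad \sup\nolimits_{A_2}|\widetilde\varphi_n|\ge s_n-o(s_n).
\]
The open set $X\setminus(Z\cup\{x,y\})$ is connected. So it has a connected, relatively compact open subset $V$ containing $A_1\cup A_2$. For large $n$, $\widetilde\varphi_n$ is harmonic on $V$. By Step 1, this contradicts Lemma \ref{lem:nodal}.
\end{proof}

\subsection{Copies of $\Phi$ inside a harmonic function}
\begin{proposition}\label{prop:copy}
Let $f\in C(K)$ be nonconstant and harmonic on $K^\circ$, and let $A\subset K^\circ$ be compact. There are a junction $z$, an integer $k$ and $c>0$ such that $z+3^{-k}W\subset K^\circ$ is a union of four $k$-cells and
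\begin{equation}\label{copy}
\sum_{g\in G}\big|f(z+3^{-k}gx)-f(z+3^{-k}gy)\big|\ge c\,|\Phi(x)-\Phi(y)|\quad\text{for }x,y\in A .
\end{equation}
With the same $z,k,c$, this holds for all functions harmonic on $K^\circ$ that are uniformly close to $f$.
\end{proposition}
\begin{proof}
Write $\bar x=(-x_1,x_2)$. For a junction $z$, the function $u_z(x)=f(z+3^{-k}x)-f(z+3^{-k}\bar x)$ is odd and harmonic near $0$ when $k$ is large. Whether $(u_z/h)(0)$ vanishes does not depend on $k$. We first show that this number, or its analogue for the horizontal line through $z$, is nonzero for some $z$.

Suppose not. Let $P=K_w$ be a cell with $K_w^*\subset K^\circ$. Consider a side that $P$ shares with another cell of the same level, and let $R$ be the reflection in this side. Junctions are dense in it. By (F5), the ratio of $f-f\circ R$ to a positive odd harmonic function vanishes on the whole open side. Lemma \ref{lem:flux} then gives $\cE_P(f-f\circ R,\psi)=0$ for $\psi$ supported near a point of the open side. Testing $f$ with the even extension of $\psi$ gives $\cE_P(f+f\circ R,\psi)=0$. The other sides of $P$ border holes. So $\cE_P(f,\psi)=0$ for all $\psi$ vanishing near the corners of $P$.

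For a cutoff $\chi_j$ at scale $3^{-j}$ around a corner, Lemma \ref{lem:corner} gives
\[
|\cE_P(f,\chi_jf)|\le o(\rho^{-j/2})\,O(\rho^{j/2})\to0 .
\]
Hence $\cE_P(f)=0$. So $f$ is locally constant on $K^\circ$, a contradiction.

After a diagonal reflection if necessary, we thus have a junction $z$ and $b\neq0$ such that
\[
F_k(x):=\theta^{-k}\big(f(z+3^{-k}x)-f(z+3^{-k}\bar x)\big)\longrightarrow b\,h(x)\quad\text{uniformly on }W .
\]
Here we used (F5) and $h(x/3)=\theta h(x)$. Fix $k$ with $\sup_W|F_k-bh|<\varepsilon|b|$; this is an open condition on $f$. Let $s$ be the diagonal reflection. Apply Theorem \ref{thm:gradient} on $K^\circ$ to $F_k-bh$ and $(F_k-bh)\circ s$. For $x,y\in A$, we get
\[
|b|\,|\Phi(x)-\Phi(y)|\le|F_k(x)-F_k(y)|+|F_k(sx)-F_k(sy)|+C\varepsilon|b|\,|\Phi(x)-\Phi(y)| .
\]
Taking $\varepsilon=1/(2C)$ proves \eqref{copy}.
\end{proof}

\section{Energy distribution estimates}\label{sec:energy}
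In this section, we prove Theorem \ref{thm:energy}.

\subsection{Worst-case oscillations}
For $|w|\ge2$, the set $K_w^*$ meets at most one of the left and right sides of $K$. Let $\cH_w$ be the space of bounded continuous functions on $O_w$ that are constant on that side and harmonic off it. Note that $U\in\cH_w$. For a nonempty word $v$, define
\[
d(v):=\sup\{o_{wv}(f):|w|\ge2,\ f\in\cH_w,\ o_w(f)\le1\},
\]
and
\[
S_m:=\sum_{|v|=m}d(v)^4,\qquad M_m:=\max_{|v|=m}d(v).
\]
Since $d(vv')\le d(v)d(v')$, the limits
\[
\xi:=\lim_mS_m^{1/m}=\inf_mS_m^{1/m},\qquad \zeta:=\lim_mM_m^{1/m}=\inf_mM_m^{1/m}
\]
exist. By \eqref{cacc} and (F1), $\zeta\le\rho^{-1/2}<1$. Also $\zeta\ge1/3$, because $U$ increases from $0$ to $1$ along a row of $3^k$ cells. Clearly $\xi\ge\zeta^4$.

Call $w$ \emph{$\eta$-good} for $f$ if $\osc_{K_w}f\ge\eta\,o_w(f)$. The next proposition says that, below a good cell, every harmonic function is as rough as the worst one.

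\begin{proposition}\label{prop:mult}
For each $\eta>0$ there are $m_0$ and $c>0$ with the following property. If $f\in\cH_w$ and $w$ is $\eta$-good for $f$, then for all $m\ge1$,
\[
\sum_{|v|=m+m_0}o_{wv}(f)^4\ge cS_m\,o_w(f)^4,\qquad \max_{|v|=m+m_0}o_{wv}(f)\ge cM_m\,o_w(f).
\]
\end{proposition}
\begin{proof}
We first bound $d(v)$ in terms of $\Phi$. Extend a function in $\cH_{w'}$ by reflection across the sides of $K$: oddly about its constant value on the left or right side, and evenly on the top or bottom. The result is harmonic on an open $3\times3$ block of cells of the periodic carpet $K+\mathbb Z^2$, and its oscillation is at most doubled. There are finitely many such blocks up to homothety. Each occurs in $W$, and hence in $K^\circ$. So there is a finite set $\mathcal T$ of words, with $A:=\bigcup_{\tau\in\mathcal T}K_\tau^*\subset K^\circ$, that represents them all. For nonempty $v$, the sets $K_{\tau v}^*$ lie in a fixed compact subset of $O_\tau$. Theorem \ref{thm:gradient} therefore gives
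\begin{equation}\label{dphi}
d(v)\le C\sum_{\tau\in\mathcal T}\sup_{x,y\in K^*_{\tau v}}|\Phi(x)-\Phi(y)| .
\end{equation}

Now normalize $o_w(f)=1$ and put $\tilde f=f\circ\psi_w\in C(K)$. Modulo constants, these functions form an equicontinuous family. All their limits are harmonic on $K^\circ$ and have oscillation at least $\eta$. By compactness, finitely many triples $(z,k,c)$ from Proposition \ref{prop:copy} serve the whole family. For the triple that serves $\tilde f$, \eqref{dphi} and \eqref{copy} give
\[
d(v)\le C\sum_{\tau\in\mathcal T}\sum_{g\in G}o_{[g,\tau,v]}(\tilde f),
\]
where $[g,\tau,v]$ is the address of the cell $z+3^{-k}gK_{\tau v}$. For fixed $g,\tau$, the map $v\mapsto[g,\tau,v]$ is injective.

Let $m_0$ bound all the numbers $k+|\tau|$, and let $|v|=m$. Each term on the right is at most the sum of $o_{v'}(\tilde f)$ over the boundedly many $v'\in I^{m+m_0}$ with $K_{v'}\subset K^*_{[g,\tau,v]}$. Each $v'$ is used boundedly many times. Both inequalities follow.
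\end{proof}

For $f\in C(K)$, put $\Sigma_k(f):=\sum_{|w|=k}o_w(f)^4$. Since $K_w^*$ is a connected union of at most nine cells,
\begin{equation}\label{nine}
\Sigma_k(f)\le9^4\sum_{|w|=k}(\osc_{K_w}f)^4 .
\end{equation}
With $\eta_0=1/11$, the words that are not $\eta_0$-good contribute at most $\Sigma_k(f)/2$ to the right side. Hence
\begin{equation}\label{good}
\sum_{|w|=k,\ w\ \eta_0\text{-good}}o_w(f)^4\ge\frac{\Sigma_k(f)}{2\cdot9^4}.
\end{equation}

\subsection{The two exponents}
\begin{lemma}\label{lem:exact}
$S_m\asymp\xi^m$ and $\Sigma_k(U)\asymp\xi^k$.
\end{lemma}
\begin{proof}
By the definition of $S_m$, Proposition \ref{prop:mult} and \eqref{good}, for $k\ge2$,
\[
\Sigma_{k+m}(U)\le S_m\Sigma_k(U),\qquad \Sigma_{k+m+m_0}(U)\ge cS_m\Sigma_k(U).
\]
Iterating the second inequality and comparing with the first gives $(cS_m)^j\le S_{j(m+m_0)}$. Letting $j\to\infty$ gives $cS_m\le\xi^{m+m_0}$. As $S_m\ge\xi^m$, the first claim follows. The second is then the case $k=2$ above.
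\end{proof}

\begin{proposition}\label{prop:gap}
$\xi>\zeta^4$.
\end{proposition}
\begin{proof}
Suppose $\xi=\zeta^4$. By Lemma \ref{lem:exact}, $M_m\asymp\zeta^m$ and $\Sigma_n(U)\le C\zeta^{4n}$. In particular $o_w(U)\le C_1\zeta^{|w|}$ for all $w$.

Let $n$ be large. Proposition \ref{prop:mult}, applied to a good word of length $2$ on which $U$ is nonconstant, gives $v\in I^n$ with $o_v(U)\ge c\zeta^n$. Let $v|k$ be its prefix of length $k$. For $2\le k<n$ we have $o_v(U)\le M_{n-k}\,o_{v|k}(U)$, so
\[
o_{v|k}(U)\ge c_1\zeta^k .
\]
Fix an integer $L\ge2$ with $9C_1\zeta^L\le c_1/2$, and let $k+L\le n$. The oscillation of $U$ on $K^*_{v|k}$ is at most the sum of its oscillations on the $(k+L)$-cells in that set. The cells in $K^*_{v|(k+L)}$ contribute at most $c_1\zeta^k/2$. So there is a $(k+L)$-cell $K_{w_k}\subset K^*_{v|k}$, not contained in $K^*_{v|(k+L)}$, with $\osc_{K_{w_k}}U\ge c\zeta^k$.

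The word $w_k$ is $\eta$-good for some $\eta$ independent of $k$ and $n$. If $n-k$ exceeds a constant, Proposition \ref{prop:mult} shows that the descendants of $w_k$ contribute at least $c\zeta^{4n}$ to $\Sigma_n(U)$. The cells $K_{w_k}$ with $k\in L\mathbb Z$ do not overlap. Hence $\Sigma_n(U)\ge cn\zeta^{4n}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Put
\[
\lambda:=\rho^2\xi,\qquad\mu:=\rho\zeta^2 .
\]
Then $\mu^2<\lambda$ by Proposition \ref{prop:gap}. By (F1) and \eqref{cacc}, for $|w|=k$,
\[
c\rho^k(\osc_{K_w}U)^2\le\Gamma(U)(K_w)\le C\rho^ko_w(U)^2 .
\]
With \eqref{nine} and Lemma \ref{lem:exact}, this gives both estimates of the theorem.

Since $\sum_w\Gamma(U)(K_w)=\cE(U)$, we have $\lambda\le\mu$. So $\lambda^2<\lambda$, that is, $\lambda<1$. Finally, suppose $\lambda\le1/8$. Then the martingale of densities $8^k\Gamma(U)(K_w)$ is bounded in $L^2$ of the Hausdorff measure. So $\Gamma(U)$ is absolutely continuous, contrary to (F2).
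\end{proof}

\section{Stochastic homogenization}\label{sec:homog}
In this section, we show that the random graph has the same exponents $\lambda$ and $\mu$. We extend $U_n$ to a continuous function on $K$, using a partition of unity subordinate to the $3^{-n-2}$-neighborhoods of the $n$-cells. The extension takes the value $U_n(v)$ at some point of $K_v$.

\subsection{Concentration of resistances}
For a word $w$, put $j=n-|w|$. The subgraph of $G_n$ inside $K_w$ is a copy of $G_j$. Let $R_w(x,y)$, for $x,y\in I^j$, be its effective resistance with respect to $\cD^\omega_j$. Let $r_j(x,y)$ be the smallest median of $R_w(x,y)$. It depends on $w$ only through $j$, and is invariant under the symmetries of the square. Let $\Omega_n$ be the event that
\[
|R_w(x,y)-r_j(x,y)|\le1/n\quad\text{for all $w$ with $j\ge\sqrt n/2$ and all }x,y\in I^j .
\]

\begin{lemma}\label{lem:conc}
$\mathbb P(\Omega_n)\ge1-e^{-n^2}$ for large $n$.
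\end{lemma}
\begin{proof}
By Thomson's principle, $R_w(x,y)=\rho^{-j}\min_J\sum_eJ_e^2/\omega_e$, where $J$ ranges over the unit flows from $x$ to $y$. This is a concave function of the variables $1/\omega_e\in[0,1]$. The optimal flow satisfies $|J_e|\le1$, and $\sum_eJ_e^2\le C\rho^j$ by (F6). So the squared norm of the gradient is $\rho^{-2j}\sum_eJ_e^4\le C\rho^{-j}$. Talagrand's inequality for convex Lipschitz functions \cite{Talagrand} gives
\[
\mathbb P\big(|R_w(x,y)-r_j(x,y)|>1/n\big)\le4\exp(-c\rho^j/n^2).
\]
There are at most $C^n$ triples $(w,x,y)$, and $j\ge\sqrt n/2$.
\end{proof}

\subsection{Harmonic approximation}
Let $n_i\to\infty$ and $\omega_i\in\Omega_{n_i}$, and let $w_i$ be words with $|w_i|\ge2$ and $j_i:=n_i-|w_i|\ge\sqrt{n_i}$. Rescale by $\psi_{w_i}^{-1}$. Along a subsequence, the sets $K^*_{w_i}$ become one fixed union $Y$ of unit cells, in a fixed position relative to the sides of $K$. For a union $P\subset Y$ of cells of a common level, let $\cD_i^P$ be the energy of the edges inside $P$, with the factor $\rho^{j_i}$.

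\begin{lemma}\label{lem:gamma}
Along a further subsequence, for each such $P$ there is $c_P>0$ for which the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $f_i\to f\in C(P)$ uniformly, then $\liminf\cD_i^P(f_i)\ge c_P\cE_P(f)$.
\item If $f\in C(P)$ has finite energy, there are $f_i\to f$ uniformly with $\cD_i^P(f_i)\to c_P\cE_P(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the compactness of $\Gamma$-convergence in $L^2(K)$ \cite{DalMaso} and a diagonal argument. Thus we may assume that on every $\ell$-cell of $Y$, identified with $K$, the forms $\cD^{\omega_i}_{j_i-\ell}$ have a $\Gamma$-limit. The limit is quadratic and Markovian. By (F6) and \eqref{avg}, it has domain $\cF$ and is comparable to $\cE$, so it is a resistance form.

By (F6), $L^2$-convergent sequences of bounded energy converge uniformly. So the resistance metric of the limit is the limit of the discrete ones, which is $\lim_ir_{j_i-\ell}$. A resistance form is determined by its resistance metric \cite[Section 2.3]{Kigami01}. Hence the limit is the same form $\cE^{(\ell)}$ on all $\ell$-cells, and it is invariant under the symmetries of the square.

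Let $P$ be a union of $\ell$-cells $P_1,\dots,P_N$, and let $\psi_{P_s}:K\to P_s$ be the homotheties. We show that (a) and (b) hold with the limit
\[
\cE'_P(f):=\rho^\ell\sum_s\cE^{(\ell)}(f\circ\psi_{P_s})
\]
in place of $c_P\cE_P(f)$. For (a), discard the edges between different cells $P_s$.

For (b), let $g_i$ be a recovery sequence for $f$ on each $P_s$ separately, and let $\bar f_i$ be the cell averages of $f$. Take a cutoff $\chi$ of finite energy that vanishes near the sides of the cells $P_s$ and equals $1$ off their $\delta$-neighborhood. Let $\chi_i$ be its cell averages, and put $f_i=\chi_ig_i+(1-\chi_i)\bar f_i$. Writing $\langle\cdot\rangle_e$ for the mean over the two ends of $e$,
\begin{equation}\label{leibniz}
\nabla_ef_i=\langle\chi_i\rangle_e\nabla_eg_i+(1-\langle\chi_i\rangle_e)\nabla_e\bar f_i+\langle g_i-\bar f_i\rangle_e\nabla_e\chi_i .
\end{equation}
The last term has vanishing energy, because $g_i-\bar f_i\to0$ uniformly and $\chi_i$ has bounded energy. By convexity and \eqref{avg},
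\[
\limsup\cD_i^P(f_i)\le\cE'_P(f)+C\,\Gamma(f)(2\delta\text{-neighborhood of the sides}).
\]
By (F2), the error tends to $0$ with $\delta$. A diagonal argument gives (b).

Taking for $P$ a single $\ell$-cell, divided into $(\ell+k)$-cells, we obtain
\[
\cE^{(\ell)}(f)=\rho^k\sum_{|v|=k}\cE^{(\ell+k)}(f\circ\psi_v)\quad\text{for all }k .
\]
By (F4), each $\cE^{(\ell)}$ is a multiple of $\cE$. So $\cE'_P$ is a multiple of $\cE_P$.
\end{proof}

Put $K_w^\flat:=\bigcup_{i\in I}K^*_{wi}$. This is a compact subset of $O_w$ that contains $K_w$ and all $K^*_{wv}$ with $v$ nonempty.

\begin{proposition}\label{prop:approx}
Let $\varepsilon>0$. For large $n$, the following holds on $\Omega_n$. For every $w$ with $2\le|w|\le n-\sqrt n$ there is $f\in\cH_w$ with
\[
o_w(f)\le o_w(U_n)\quad\text{and}\quad\sup\nolimits_{K_w^\flat}|U_n-f|\le\varepsilon\,o_w(U_n).
\]
\end{proposition}
\begin{proof}
Suppose this fails along $n_i,\omega_i,w_i$, and use the setting of Lemma \ref{lem:gamma}. Let $f_i$ be $U_{n_i}$, rescaled, and normalized to have oscillation $1$ on $Y$ and to vanish somewhere in $Y$. If $Y$ meets the left or right side, let $f_i$ vanish on the cells along that side.

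Let $\chi$ be a discretized cutoff supported in the rescaled set $O_{w_i}$. Testing the equation of $f_i$ with $\chi^2f_i$ gives
\begin{equation}\label{dcacc}
\sum_{e}\omega_e\big(\nabla_e(\chi f_i)\big)^2=\sum_{e=\{x,y\}}\omega_ef_i(x)f_i(y)(\nabla_e\chi)^2 .
\end{equation}
So the $f_i$ have locally bounded energy. By (F6), a subsequence converges locally uniformly to a continuous function $f$. It has oscillation at most $1$, and it vanishes on the left or right side. It remains to show that $f$ is harmonic off that side, which gives a contradiction.

Let $\psi$ be a test function. Choose a union $P$ of small cells, inside the rescaled $O_{w_i}$, that is a neighborhood of the support of $\psi$. Let $\psi_i$ be a recovery sequence for $\psi$ on $P$. By \eqref{leibniz}, we may multiply it by a cutoff, so that it is supported close to the support of $\psi$. Then $\cD_i^P(f_i,\psi_i)=0$. By Lemma \ref{lem:gamma}(a), for all $t\in\R$,
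\[
c_P\cE_P(\psi+tf)\le\liminf\cD^P_i(\psi_i+tf_i)\le c_P\cE_P(\psi)+Ct^2 .
\]
Hence $\cE(f,\psi)=0$.
\end{proof}

\subsection{Energies of edges}
Put $t_e:=\rho^{n/2}\nabla_eU_n$ and $a_e:=t_e^2$, so that $\cC_n=\sum_e\omega_ea_e$.

\begin{proposition}\label{prop:edges}
Uniformly on $\Omega_n$,
\[
\sum_ea_e^2=\lambda^{n+o(n)},\qquad\max_ea_e\le\mu^{n+o(n)} .
\]
\end{proposition}
\begin{proof}
Let $m_0$ be given by Proposition \ref{prop:mult} for $\eta=\eta_0/2$. Fix $m$, choose $\varepsilon$ small in terms of $m$, and let $n$ be large. For $2\le|w|\le n-\sqrt n$, take $f$ from Proposition \ref{prop:approx}. Then
\[
|o_{wv}(U_n)-o_{wv}(f)|\le2\varepsilon\,o_w(U_n)\quad\text{for all nonempty }v .
\]
In particular $o_{wv}(U_n)\le(d(v)+2\varepsilon)o_w(U_n)$. If $w$ is $\eta_0$-good for $U_n$, then $\osc_{K_w}f\ge\eta\,o_w(U_n)\ge\eta\,o_w(f)$, so Proposition \ref{prop:mult} applies to $f$. Together with \eqref{good}, this gives, for $2\le k\le n-\sqrt n$,
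\begin{gather*}
\Sigma_{k+m}(U_n)\le2S_m\Sigma_k(U_n),\qquad\Sigma_{k+m+m_0}(U_n)\ge cS_m\Sigma_k(U_n),\\
\max_{|w|=k+m}o_w(U_n)\le2M_m\max_{|w|=k}o_w(U_n),
\end{gather*}
where $c$ does not depend on $m$.

Start from $\Sigma_2(U_n)\asymp1$, and iterate each inequality up to a level $k=n-\sqrt n+O(m)$. At that level, each $K_w^*$ meets $e^{O(\sqrt n)}$ cells of level $n$. Hence
\[
\sum_e(\nabla_eU_n)^4=e^{O(\sqrt n)}\,\Sigma_k(U_n),\qquad\max_e|\nabla_eU_n|\le\max_{|w|=k}o_w(U_n).
\]
Let $n\to\infty$ and then $m\to\infty$, and recall that $\lambda=\rho^2\xi$ and $\mu=\rho\zeta^2$.
\end{proof}

\section{Gaussian fluctuations}\label{sec:clt}
In this section, we prove Theorem \ref{thm:main}. The method is that of \cite{Rossignol}; we give the details needed for our boundary conditions. Put
\[
Z_n:=\E\sum_ea_e^2 .
\]
Always $\sum_ea_e\le\cC_n\le C$. So Lemma \ref{lem:conc}, Proposition \ref{prop:edges} and the inequality $\mu^2<\lambda$ give
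\begin{equation}\label{moments}
Z_n=\lambda^{n+o(n)},\qquad\E\sum_ea_e^3=o(Z_n^{3/2}),\qquad\E\sum_ea_e^4=o(Z_n^2).
\end{equation}

\subsection{Influences}
For an edge $e$, let $\varphi_e$ vanish on the cells meeting the left and right sides, and satisfy
\[
\sum_f\omega_f\nabla_f\varphi_e\nabla_f\psi=\nabla_e\psi
\]
for all $\psi$ vanishing on those cells. Put $P(e,f):=\nabla_f\varphi_e$. This kernel is symmetric, and
\[
\sum_f\omega_fP(e,f)^2=P(e,e)\le1/\omega_e .
\]

\begin{lemma}\label{lem:tail}
$\sum_{f:\,\dist(e,f)>R}P(e,f)^2\le C/\log R$ for $R\ge2$, where $\dist$ is the distance in $\mathbb Z^2$.
\end{lemma}
\begin{proof}
Contract the two sides to a single vertex. Then $\varphi_e$ is harmonic except at the ends of $e$, and it vanishes at that vertex. So $|\varphi_e|\le P(e,e)\le1$. On $\mathbb Z^2$ there is a function $\chi$ that vanishes at the ends of $e$, equals $1$ on the edges at distance greater than $R$, and satisfies $\sum_f(\nabla_f\chi)^2\le C/\log R$. Test with $\chi^2\varphi_e$, as in \eqref{dcacc}.
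\end{proof}

Let $\Delta_e:=\mathrm{Id}-\E_e$, where $\E_e$ integrates over $\omega_e$.

\begin{lemma}\label{lem:infl}
We have $|\Delta_e\cC_n|\le Ca_e$ and $\E(\Delta_e\cC_n)^2\asymp\E a_e^2$. For $e\ne f$,
\[
|\Delta_e\Delta_f\cC_n|\le C(a_e+a_f)|P(e,f)| .
\]
\end{lemma}
\begin{proof}
Change $\omega_e$ by $\delta$ within $[1,\Lambda]$, and mark the new quantities with a prime. Put $q=1+\delta P(e,e)\in[\Lambda^{-1},\Lambda]$. The equations for $U_n$ and $\varphi_e$ give
\[
t_e'=t_e/q,\qquad P'(e,f)=P(e,f)/q,\qquad t_f'=t_f-\delta t_e'P(e,f),\qquad\cC_n'-\cC_n=\delta a_e/q .
\]
Thus $a_e$ is comparable to a quantity independent of $\omega_e$, and the first two claims follow.

The same formulas show that changing $\omega_e$ or $\omega_f$ changes $a_e+a_f$ and $|P(e,f)|$ by at most a bounded factor. The last claim follows by integrating $\partial_{\omega_e}\partial_{\omega_f}\cC_n=-2t_et_fP(e,f)$.
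\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Write the orthogonal Hoeffding decomposition $\cC_n-\E\cC_n=\sum_{S\ne\emptyset}F_S$, where $S$ ranges over sets of edges and
\[
F_S=\Big(\prod_{e\in S}\Delta_e\Big)\E[\cC_n\mid\omega_f,\ f\in S].
\]
By Lemma \ref{lem:infl},
\begin{align*}
\sum_S|S|\,\E F_S^2&=\sum_e\E(\Delta_e\cC_n)^2\asymp Z_n,\\
\sum_S|S|(|S|-1)\,\E F_S^2&=\sum_{e\ne f}\E(\Delta_e\Delta_f\cC_n)^2\le CZ_n .
\end{align*}
The first line gives $\Var(\cC_n)\le CZ_n$. By the Cauchy--Schwarz inequality,
\[
cZ_n^2\le\Var(\cC_n)\sum_S|S|^2\,\E F_S^2\le CZ_n\Var(\cC_n).
\]
So $\Var(\cC_n)\asymp Z_n=\lambda^{n+o(n)}$, which is the first assertion.

Let $F^R$ be the sum of the $F_S$ with $\operatorname{diam}S\le R$. By Lemmas \ref{lem:tail} and \ref{lem:infl},
\begin{equation}\label{trunc}
\Var(\cC_n-F^R)\le\sum_{\dist(e,f)>R}\E(\Delta_e\Delta_f\cC_n)^2\le\frac{C\Var(\cC_n)}{\log R}.
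\end{equation}
Fix $R$ so large that $\varsigma_n^2:=\Var(F^R)\ge\Var(\cC_n)/2$. Order the edges, and write $F^R=\sum_eY_e$, where $Y_e$ collects the sets $S$ whose first edge is $e$. Then $Y_e$ is centered and depends only on the conductances within distance $R$ of $e$. It is a sum of boundedly many terms, each obtained from $\Delta_e\cC_n$ by conditional expectations and boundedly many operators $\Delta_f$. So
\[
\E|Y_e|^p\le C_R\,\E a_e^p\quad\text{for }p=3,4 .
\]
The variables $Y_e$ have a dependency graph whose degree is bounded in terms of $R$. By Stein's method for dependency graphs \cite[Section 3]{Ross}, the Wasserstein distance from $F^R/\varsigma_n$ to the standard Gaussian is at most
\[
C_R\Big(\varsigma_n^{-3}\sum_e\E|Y_e|^3+\varsigma_n^{-2}\Big(\sum_e\E Y_e^4\Big)^{1/2}\Big).
\]
This tends to $0$ by \eqref{moments}. Letting $R\to\infty$ in \eqref{trunc} completes the proof.\qed

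\appendix
\section{Proof of the Harnack inequality for two nodal domains}\label{app}
In this appendix, we prove Lemma \ref{lem:nodal}. If the inequality failed, the region where $\varphi$ is small would touch both nodal domains in three separate places. This would embed $K_{3,3}$ in the plane.

Shrinking $V$, we assume that it is bounded. Suppose that there are admissible functions $\varphi_n$ with $\sup_{A_2}|\varphi_n|=1$ and $\sup_{A_1}|\varphi_n|\to0$.\smallskip

\noindent\emph{Step 1. A level at which the front hardly moves.} Put $F_n(t)=\{z\in\overline V:|\varphi_n(z)|\ge t\}$. For an integer $k\ge2$, the nonempty compact sets $F_n(k^{-i})$, $i\ge1$, are nested. Since $\overline V$ is compact, two consecutive ones are within Hausdorff distance $1/k$, for some $i$ bounded in terms of $k$. So, along a subsequence, there are $T_n\in(0,1/2)$ and $\varepsilon_n\to0$ such that $\sup_{A_1}|\varphi_n|<\varepsilon_nT_n$, and such that $F_n(2T_n)$ and $F_n(\varepsilon_nT_n)$ converge to the same compact set $F$.

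The set $F$ misses the interior of $A_1$. By the maximum principle, $F_n(2T_n)$ contains a continuum joining $A_2$ to $\partial V$. So $F$ contains such a continuum too, and $F\cap V$ is infinite.\smallskip

\noindent\emph{Step 2. Three paths.} Fix an interior point $o$ of $A_1$. The set $V$ remains path connected when finitely many points are removed. So we can choose, one after another, paths $\gamma_1,\gamma_2,\gamma_3$ in $V$ from $o$ to distinct points $z_1,z_2,z_3\in F$, each meeting $F$ only at its endpoint. Choose disjoint open balls $B_i$ centered at $z_i$, with closures in $V\setminus\{o\}$, such that $B_i\cap\gamma_j=\emptyset$ for $j\ne i$.

From now on we drop the index $n$. Let $y_i$ be the first point of $\gamma_i$ where $|\varphi|\ge\varepsilon T$, or $y_i=z_i$ if there is none. Then $|\varphi|\le\varepsilon T$ on $\gamma_i$ up to $y_i$, and $y_i\to z_i$ as $n\to\infty$. There are also points $y_i'\to z_i$ with $|\varphi(y_i')|\ge2T$.\smallskip

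\noindent\emph{Step 3. Both signs are accessible.} For large $n$, we claim that there is a path $\alpha_i^+$ in $B_i\cap\{\varphi>-T\}$ from $y_i$ to $\{\varphi>T\}$.

Otherwise $|\varphi|\le T$ on the component $V_i$ of $B_i\cap\{\varphi>-T\}$ that contains $y_i$. The function $u=(1+\varphi/T)\mathbf 1_{V_i}$ is then continuous and subharmonic on $B_i$, with $0\le u\le2$. It satisfies $u(y_i)\ge1-\varepsilon$ and $u(y_i')=0$. As $|y_i-y_i'|\to0$, this contradicts the equicontinuity given by \eqref{cacc} and (F1).

In the same way, there is a path $\alpha_i^-$ in $B_i\cap\{\varphi<T\}$ from $y_i$ to $\{\varphi<-T\}$.\smallskip

\noindent\emph{Step 4. Planarity.} The open sets $\{\varphi>T\}$ and $\{\varphi<-T\}$ are path connected. Choose a connected finite union of paths $P^+\subset\{\varphi>T\}$ containing the endpoints of the three $\alpha_i^+$. Choose $P^-\subset\{\varphi<-T\}$ in the same way. Stop $\alpha_i^\pm$ when it first meets $P^\pm$; it never meets $P^\mp$. Let $Y_i\subset B_i$ be the union of these two stopped paths without their endpoints in $P^\pm$. It is path connected and contains $y_i$.

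Stop $\gamma_i$ when it first meets $Y_i$, and let $P^0$ be the union of the three stopped paths without their endpoints. Since $|\varphi|\le\varepsilon T$ on these paths, they miss $P^\pm$.

The six sets $P^+,P^-,P^0$ and $Y_1,Y_2,Y_3$ are pairwise disjoint and path connected. Each of the first three is joined to each of the last three by a path inside their union. This gives a copy of $K_{3,3}$ in the plane, which is impossible.\qed

\end{document}
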